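# The non-cutoff Boltzmann limit of the Schrödinger equation in a static long-range random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the linear Boltzmann equation with a non-integrable collision kernel from the Schrödinger equation with a weak, time-independent Gaussian potential, in every dimension $d\ge2$. The collision operator may have any order $\theta<2$, which is the whole range in which it exists. This includes covariances with arbitrarily slow power decay and the Kolmogorov spectrum. The limit holds with overwhelming probability, with a power rate, and beyond the kinetic time. It implies quantum diffusion and an anomalous decoherence law. No Markov or paraxial approximation is made, and no diagrammatic expansion is used.

## 1. Introduction

### 1.1 Previous results

Consider
$$i\partial_t\psi=(-\tfrac12\Delta+\lambda V)\psi\quad\text{on }\mathbb R^d,\qquad \lambda\to0. \tag{1.1}$$

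*Static potentials with short-range correlations.* Spohn [18] derived the linear Boltzmann equation for small kinetic times $\lambda^2t$, and Erdős and Yau [9] for all kinetic times. Erdős, Salmhofer and Yau [8] and Hernández [14] reached times $\lambda^{-2-c}$, in expectation. Chen [6] and Butz [5] proved self-averaging at the kinetic time on the lattice. Black, Drogin and Hernández [3] proved time-averaged diffusion with high probability for the Anderson model.

*Long-range correlations.* Here the total cross section can be infinite. Bal, Komorowski and Ryzhik [1] and Gomez [10, 11] obtained the phase fluctuations, the kinetic limit and anomalous decoherence for potentials that are Markov processes in time. Paraxial limits are proved in [4, 12]. For static potentials, Chen, Komorowski and Ryzhik [7] treated the average wave function for short times. In the kinetic regime they require $d\ge3$ and correlations decaying faster than $|x|^{-2}$. The singular transport equation expected for static media is analysed as a PDE in [13].

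To my knowledge, that equation had not been derived from (1.1) for any static potential with infinite cross section. The obstacle is that the number of collisions in one kinetic time diverges like a power of $\lambda^{-1}$, while the medium is never refreshed.

### 1.2 New results

Let $d\ge2$ and $0<\theta<2$. Assume that $S=m^2$, where $m$ is real, even and smooth on $\mathbb R^d\setminus\{0\}$, and
$$|\partial^\beta m(p)|\le C_{\beta,n}\,|p|^{-(d-1+\theta)/2-|\beta|}(1+|p|)^{-n}\quad\text{for all }\beta,n. \tag{A}$$
Let $V$ be a centered Gaussian field with
$$\mathbb E\,(V(x)-V(x'))^2=2\int\big(1-\cos p\cdot(x-x')\big)S(p)\,dp .$$
An additive constant in $V$ only changes the phase of $\psi$. Almost surely $V$ is smooth and subquadratic, so the Hamiltonian is essentially self-adjoint. Examples are:

- stationary fields with covariance $(1+|x|^2)^{-\alpha/2}$, for any $\alpha>0$;
- the Kolmogorov spectrum $S=|p|^{-11/3}e^{-|p|^2}$ in $d=3$, where $\theta=5/3$.

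Put $\omega(k)=|k|^2/2$ and
$$\mathcal L[S]h(k)=2\pi\ \mathrm{p.v.}\!\int S(k'-k)\,\delta(\omega(k')-\omega(k))\,(h(k')-h(k))\,dk'.$$
Write $\mathcal L=\mathcal L[S]$ and $\mathcal G=k\cdot\nabla_x+\mathcal L$.

Let $X$ and $P=-i\nabla$ be position and momentum. For a symbol $a(x,k)=\int e^{i(\xi\cdot x+y\cdot k)}\hat a(d\xi,dy)$, with $\hat a$ a measure, set
$$|a|_N=\int(1+|\xi|+|y|)^N\,d|\hat a|,\qquad \operatorname{Op}(a)=\int W_{\xi,y}\,d\hat a,\qquad W_{\xi,y}=e^{i(\lambda^2\xi\cdot X+y\cdot P)}.$$
Then $\langle\psi,\operatorname{Op}(a)\psi\rangle$ is the rescaled Wigner transform of $\psi$ tested against $a$. Fix $M\ge2$ and let $K=\{1/M\le|k|\le M\}$.

**Theorem 1.** *Assume (A). There are $c>0$ and $N$, depending only on $d$ and $\theta$, with the following property. Let $\psi$ solve (1.1) with deterministic initial data satisfying*
$$\|\psi_0\|=1,\qquad \|\nabla\psi_0\|+\lambda^2\||x|\psi_0\|\le M.$$
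*Let $a$ be supported in $\mathbb R^d\times K$, with $|a|_N\le1$. Then for every $n$,*
$$\mathbb P\Big(\sup_{0\le\tau\le\lambda^{-c}}\big|\langle\psi(\tau/\lambda^2),\operatorname{Op}(a)\psi(\tau/\lambda^2)\rangle-\langle\psi_0,\operatorname{Op}(e^{\tau\mathcal G}a)\psi_0\rangle\big|>\lambda^c\Big)\le C_n\lambda^n,$$
*where $C_n$ depends only on $n$, $m$ and $M$.*

Thus the Wigner transform is self-averaging and follows $\partial_\tau W+k\cdot\nabla_xW=\mathcal LW$. The range of $\theta$ is optimal: if $S\gtrsim|p|^{-d-1}$ near $0$, then $\mathcal Lh=+\infty$ at any nondegenerate minimum of $h$ on a sphere.

**Corollary 2 (quantum diffusion).** *Suppose also that $S$ has a positive lower bound on bounded sets. Fix a unit vector $\psi_0\in L^2$, and let $\tau\to\infty$ with $\tau\le\lambda^{-c}$. For every Schwartz function $F$, in probability,*
$$\int F(\lambda^2x/\sqrt\tau)\,|\psi(\tau/\lambda^2,x)|^2dx\ \to\ \int\big(e^{\nabla\cdot\mathsf D(|k|)\nabla}F\big)(0)\,|\hat\psi_0(k)|^2dk .$$
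*Here $\|\hat\psi_0\|=1$, and $\mathsf D_{ij}(|k|)$ is the spherical average of $k_i(-\mathcal L)^{-1}k_j$.*

**Corollary 3 (anomalous decoherence).** *Suppose that (A) holds and $|p|^{d-1+\theta}S(p)\to s_0>0$ as $p\to0$. Let $\psi_0$ be as in Theorem 1, with $\hat\psi_0$ supported in $K$. There is $c'>0$ such that, if $\ell\to\infty$ with $\ell\le\lambda^{-c'}$ and $t=s\lambda^{-2}\ell^{-\theta}$, then for fixed $s\ge0$ and $y$,*
$$\int\overline{\psi(t,x)}\,\psi(t,x+\ell y)\,dx-\int e^{i\ell y\cdot k}\,e^{-s\sigma_\theta|y_k^\perp|^\theta/|k|}\,|\hat\psi_0(k)|^2dk\ \to\ 0$$
*in probability. Here $y_k^\perp$ is the component of $y$ orthogonal to $k$, and $\sigma_\theta=2\pi s_0\int_{\mathbb R^{d-1}}(1-\cos q_1)|q|^{-(d-1+\theta)}dq$.*

Corollary 3 is the static counterpart of the decoherence law in [11]. It covers only $\ell\le\lambda^{-c'}$, whereas [11] treats all intermediate scales of the Markov model. The exponents $c$ and $c'$ are small and are not optimized.

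### 1.3 Method

The proof has three new ingredients.

1. We replace $\omega$ by a dispersion relation whose velocities all point into a half-space. The accumulated force is then an operator-valued martingale in *space*, up to a small drift (Section 4). This gives square-root cancellation in operator norm, although the propagator is far from the free one. Looking ahead into unvisited medium is an idea from classical stochastic acceleration [15].
2. We transfer these bounds to the true Hamiltonian (Section 5).
3. A dilation identity shows that the resolvent is locally close to the free resolvent, which excludes recollisions (Section 6).

From Black, Drogin and Hernández [2, 3] I take the use of noncommutative moment inequalities, and the combination of an $\ell^4$ resolvent bound with Gaussian concentration and integration by parts.

Since (A) persists when $\theta$ is increased, in proving Theorem 1 we assume $1<\theta<2$. We set
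$$\gamma=1-\theta/2\in(0,\tfrac12).$$

## 2. The limit equation

Choose a smooth radial $\Phi$ with values in $[0,1]$, equal to $0$ for $|p|\le\frac12$ and to $1$ for $|p|\ge1$, such that $\sqrt{1-\Phi^2}$ is smooth. For dyadic $r\ge1$ define smooth functions by $\varphi_1=\Phi$ and $\varphi_r^2=\Phi(rp)^2-\Phi(rp/2)^2$ for $r\ge2$. Then $\sum_r\varphi_r^2=1$ away from $0$.

**Lemma 4.** *(a) Let $S'$ be even, with $|\partial^\beta S'|\lesssim|p|^{-(d-1+\theta)-|\beta|}$. For $h$ supported in $K$, in either the $L^2$ or the $L^\infty$ norm,*
$$\|\mathcal L[S'\varphi_r^2]h\|\lesssim\min\Big(r^\theta\|h\|,\ r^{-2\gamma}\max_{|\beta|\le2}\|\partial^\beta h\|\Big).$$
*(b) For every $N$ there is $N'$ such that, for $a$ supported in $\mathbb R^d\times K$,*
$$|e^{\tau\mathcal G}a|_N+|\mathcal Ge^{\tau\mathcal G}a|_N\lesssim(1+\tau)^{N'}|a|_{N'}.$$

*Proof.* (a) The kernel has mass $O(r^\theta)$, which gives the first bound. For the second, use normal coordinates $v$ on the sphere around $k$, and Taylor's formula along great circles. The remainder gains $r^{-2}$; in $L^2$ we use here that the geodesic flow preserves measure. The linear term also gains $r^{-2}$, because the part of the kernel that is odd in $v$ is smaller by a factor $r^{-1}$.

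(b) Fix $\xi$ and consider $\partial_\tau h=(i\xi\cdot k+\mathcal L)h$ on an annulus. First replace $m$ by $m\Phi(R\,\cdot)$. This makes $\mathcal L$ bounded, and (A) holds uniformly in $R$.

Let $Z$ range over the rotation fields and $k\cdot\nabla_k$. Words $Z^I$ of length at most $n$ define a norm $\|h\|_n$ equivalent to that of $H^n$. A change of variables gives
$$[Z,\mathcal L[S']]=\mathcal L[ZS'+c_ZS'],$$
with $c_Z=0$ for rotations and $c_Z=d-2$ for the dilation.

Let $|I|\le n$ and let $\mathcal E$ be the Dirichlet form of $\mathcal L$. Then $\frac12\partial_\tau\|Z^Ih\|^2$ equals $-\mathcal E(Z^Ih)$ plus three kinds of commutator terms.

- Transport terms are $O(|\xi|\,\|h\|_n\|h\|_{n-1})$.
- Terms with at least two commutators on $\mathcal L$ are $O(\|h\|_n^{2-\gamma}\|h\|_{n-2}^{\gamma})$, by summing (a) over $r$.
- Terms with one commutator on $\mathcal L$ have an even kernel $mm'$ with $|m'|\lesssim|p|^{-(d-1+\theta)/2}$. Symmetrization in $k,k'$ and Cauchy–Schwarz bound them by
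$$\mathcal E(Z^Ih)^{1/2}\Big(\sum_r\min\big(r^\theta\|h\|_{n-1}^2,\ r^{\theta-2}\|h\|_n^2\big)\Big)^{1/2}\lesssim\mathcal E(Z^Ih)^{1/2}\|h\|_n^{1-\gamma}\|h\|_{n-1}^\gamma .$$

After absorbing $\mathcal E$, we obtain $\partial_\tau\|h\|_n^\gamma\lesssim\langle\xi\rangle\|h\|_{n-1}^\gamma$. The $L^2$ norm does not increase, so
$$\|h(\tau)\|_n\lesssim(1+\langle\xi\rangle\tau)^{n/\gamma}\|h(0)\|_n.$$

By (a) and interpolation, the solutions converge in every $H^n$ as $R\to\infty$. The limit is the unique smooth solution, by dissipativity. It acts separately on each sphere and contracts the supremum norm. Finally write $a=\int e^{i\xi\cdot x}e^{iy\cdot k}b(k)\,d\hat a$, where $b=1$ on $K$ is supported in a larger annulus, and integrate the estimate. ∎

## 3. Reduction and tools

### 3.1 Conventions

A small $\kappa>0$ will be chosen in Section 7. Put
$$\Theta=\lambda^{-\kappa},\qquad \eta_1=\lambda^2/\Theta,\qquad T=1/\eta_1,\qquad \eta_*=\lambda^2\Theta^{12},\qquad\eta_0=\lambda^{\gamma/4}.$$
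Let $L\asymp\lambda^{-2-\gamma}$ be dyadic.

Exponents denoted by $C$ depend only on $d$ and $\theta$, and **not on $\kappa$**. Implicit constants and numbers of derivatives may depend on $\kappa$. We always take $\lambda$ small.

A quantity is *negligible* if it is $O(\lambda^n)$ for every $n$. An event holds *w.o.p.* (with overwhelming probability) if its complement has negligible probability, uniformly in the parameters. We may intersect polynomially many such events.

The random variables estimated below have crude bounds $O_q(\lambda^{-C})$ in every $L^q(\mathbb P)$. Hence w.o.p. bounds pass to moments and to conditional expectations, with negligible errors. Conversely, bounds on all moments give w.o.p. bounds at the cost of a factor $\Theta$.

### 3.2 The potential

Let $\Xi_r$ be independent white noises and $v_r(x)=(2\pi)^{-d/2}\int m\varphi_re^{ip\cdot x}dp$. Up to a constant, the potential has the law of $\sum_r\big(v_r*\Xi_r-(v_r*\Xi_r)(0)\big)$. By (A),
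$$|\partial^\beta v_r(x)|\lesssim r^{1/2-\gamma-d/2-|\beta|}\langle x/r\rangle^{-n}.$$

For $r\le L$, cut $v_r$ off smoothly so that it is supported in $|x|\le\Theta r$. This change is negligible. Let $\zeta$ be a smooth cutoff at scale $L$, equal to $1$ on $|x|\le L$ and supported in $|x|\le2L$. Set
$$V_r=\zeta\,(v_r*\Xi_r)\quad(r\le L),\qquad V_{2L}=\zeta\sum_{r>L}\big(v_r*\Xi_r-(v_r*\Xi_r)(0)\big).$$

**From now on** $V=\sum_{r\le2L}V_r$ and $H=H_0+\lambda V$, where $H_0=\omega(P)$. Partial sums are written $V_{\le r}$ and $V_{>r}$. Gaussian tails and Sobolev embedding on unit cubes give, w.o.p.,
$$\|\partial^\beta V_r\|_\infty\lesssim\Theta r^{1/2-\gamma-|\beta|},\qquad\|\nabla V\|_\infty\lesssim\Theta,\qquad\lambda\|V\|_\infty\le\lambda^\gamma. \tag{3.1}$$
The first bound also holds if $\Xi_r$ is restricted to a given set.

It suffices to prove Theorem 1 for this $H$. Indeed, conservation of energy gives
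$$\|\nabla e^{-itH}\psi_0\|\lesssim1,\qquad\||x|e^{-itH}\psi_0\|\lesssim\lambda^{-2}+|t|. \tag{3.2}$$
Up to a phase, $\zeta(2x)e^{-itH}\psi_0$ therefore solves the original equation with error $O(1/L)$. The two evolutions differ by $O(T/L)=O(\Theta\lambda^\gamma)$ for $t\le T$.

For $w=(r,x')$ put $v_w(x)=\zeta(x)v_r(x-x')$. Write $\int_{\le r'}dw=\sum_{r\le r'}\int dx'$, and let $\mathbb E_{\le r'}$ be expectation over the $\Xi_r$ with $r\le r'$. Let $\partial_w$ be the derivative with respect to the noise, so that $\partial_wV=v_w$. We use Gaussian integration by parts and the Gaussian Poincaré inequality [16]: for $2\le q<\infty$,
$$\|Q-\mathbb E_{\le r'}Q\|_{L^q(\mathbb P)}\lesssim_q\Big\|\Big(\int_{\le r'}|\partial_wQ|^2dw\Big)^{1/2}\Big\|_{L^q(\mathbb P)}. \tag{3.3}$$

### 3.3 Operator estimates

We have $[F(X),W_{\xi,y}]=(F(X)-F(X+y))W_{\xi,y}$. Taylor's formula then gives
$$[F,\operatorname{Op}(a)]=\sum_{1\le|\beta|<n}c_\beta\,\partial^\beta F\operatorname{Op}(\partial_k^\beta a)+O(\|\nabla^nF\|_\infty|a|_n). \tag{3.4}$$
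Disintegrating $\hat a$, write $a=\int e^{i\xi\cdot x}a_\xi(k)\,\nu(d\xi)$, where $\int\langle\xi\rangle^j\|a_\xi\|_{C^l}\,d\nu\lesssim|a|_{j+l}$. Then
$$\operatorname{Op}(a)=\int e^{i\lambda^2\xi\cdot X/2}\,a_\xi(P)\,e^{i\lambda^2\xi\cdot X/2}\,\nu(d\xi). \tag{3.5}$$
In particular, if a bounded function $b$ vanishes on a fixed neighbourhood of the $k$-support of $a$, then
$$\|b(P)\operatorname{Op}(a)\|\lesssim\lambda^{2n}|a|_n. \tag{3.6}$$

Let $H'$ be self-adjoint, $F$ bounded and $\Pi=\mathbf 1(|H'-E|\le\eta)$. Conjugation by $e^{isH'}$ changes $\Pi F\Pi$ by at most $2\eta s\|\Pi F\Pi\|$. Hence
$$\|\Pi F\Pi\|\le8\eta\,\Big\|\int_0^{1/(4\eta)}e^{isH'}Fe^{-isH'}ds\Big\|. \tag{3.7}$$

The next estimate is standard; we include its short proof.

**Lemma 5.** *If $\|\nabla^nF\|_\infty\lesssim\mu r^{-n}$ for $n\le d+2$, then every bounded operator $Z$ satisfies*
$$\|[F(X),Z]\|\lesssim\mu r^{-1}\max_j\|[X_j,Z]\|.$$
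*The same holds with $P$ in place of $X$.*

*Proof.* Rescale so that $\mu=r=1$, and let $\delta=\max_j\|[X_j,Z]\|$. Then $\|[e^{ip\cdot X},Z]\|\lesssim|p|\delta$. Take a real $\phi\in C_c^\infty$ with $\int\phi^2=1$, and put $\phi_y=\phi(X-y)$ and
$$Z'=\int\phi_yZ\phi_y\,dy=\int e^{ip\cdot X}Ze^{-ip\cdot X}|\hat\phi(p)|^2dp.$$
The second formula gives $\|Z-Z'\|\lesssim\delta$. If $\tilde\phi\in C_c^\infty$ equals $1$ on $\operatorname{supp}\phi$, then $[F,Z']=\int\phi_y[F\tilde\phi_y,Z]\phi_y\,dy$. Its norm is at most $\sup_y\|[F\tilde\phi_y,Z]\|$, which is $O(\delta)$ by Fourier expansion of $F\tilde\phi_y$. ∎

**Lemma 6.** *Let $d_n$ be operator-valued martingale differences such that $\sum\|d_n\|_{HS}^2$ is $O_q(\lambda^{-C})$ in every $L^q(\mathbb P)$. Suppose that w.o.p.*
$$\Big\|\sum d_n^*d_n\Big\|+\Big\|\sum d_nd_n^*\Big\|\lesssim s^2,$$
*with a deterministic $s\ge\lambda^{10}$. Then w.o.p. $\|\sum d_n\|\le\Theta s$.*

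*Proof.* The noncommutative Burkholder–Gundy inequality [17] states that, for $2\le q<\infty$,
$$\mathbb E\operatorname{tr}\Big|\sum d_n\Big|^q\lesssim_q\mathbb E\operatorname{tr}\Big(\sum d_n^*d_n\Big)^{q/2}+\mathbb E\operatorname{tr}\Big(\sum d_nd_n^*\Big)^{q/2}.$$
The constant does not depend on the dimension. Since $\operatorname{tr}Y^{q/2}\le\|Y\|^{q/2-1}\operatorname{tr}Y$ for $Y\ge0$, the right side is $O_q(s^q\lambda^{-C-20})$. Apply Markov's inequality with $q$ large. ∎

## 4. One-way Hamiltonians

Fix a compact interval $J\subset(0,\infty)$ whose interior contains $\omega(K)$. For each $e\in\{\pm e_1,\dots,\pm e_d\}$ choose real $b_e,b_e'\in C_c^\infty(\{k\cdot e>0\})$ such that

- $b_e'=1$ near $\operatorname{supp}b_e$;
- $b_0:=1-\sum_eb_e$ vanishes near $\omega^{-1}(J)$.

Choose $\omega_e(k)=g(k\cdot e)+g_\perp(k^\perp)$ equal to $\omega$ on $\operatorname{supp}b'_e$, where $g'',g_\perp\in C_c^\infty$ and
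$$0<2c_0\le g'\le C_0/2\quad\text{everywhere}.$$
Define
$$H_e=\omega_e(P)+\lambda V_{>\Theta}.$$
In this section $x_1$ denotes $x\cdot e$.

**Lemma 7 (causality).** *Let $U(t)$ be the propagator of $\omega_e(P)$ plus any bounded real potential. For $0\le t\le\lambda^{-3}$ and $\alpha\in\mathbb R$, the operators*
$$\mathbf 1(x_1\le\alpha+c_0t-\Theta)\,U(t)\,\mathbf 1(x_1\ge\alpha),\qquad\mathbf 1(x_1\ge\alpha+C_0t+\Theta)\,U(t)\,\mathbf 1(x_1\le\alpha)$$
*are negligible, uniformly in the potential.*

*Proof.* We use a Combes–Thomas argument. Let $\epsilon=\Theta^{-1/2}$. Mollify $g$ at scale $\epsilon$ with a real kernel whose Fourier transform is smooth, compactly supported and constant near $0$. This changes $g$, $g'$ and $U(t)$ negligibly.

The new $g$ is entire, and $g(k\mp i\epsilon)=g(k)\mp i\epsilon g'(k)+O(\epsilon^2)$ uniformly in real $k$. The potential commutes with $e^{\epsilon x_1}$. Therefore
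$$\|e^{-\epsilon x_1}U(t)e^{\epsilon x_1}\|\le e^{-c_0\epsilon t},\qquad\|e^{\epsilon x_1}U(t)e^{-\epsilon x_1}\|\le e^{C_0\epsilon t}.$$
Both operators in the statement then have norm at most $e^{-\epsilon\Theta}$. ∎

We record two consequences, valid for $0\le t\le\lambda^{-3}$.

First, let $I$ be a slab in $x_1$ of width $\rho\ge\Theta$. Then $\mathbf 1_IU(s)\mathbf 1_I$ is negligible for $3\rho/c_0\le|s|\le t$. The $TT^*$ argument and Schur's test give
$$\int_0^t\|\mathbf 1_IU(s)\phi\|^2ds\lesssim\rho\|\phi\|^2. \tag{4.1}$$

Second, let two potentials of size $O(1)$ agree on $\{x_1\le\alpha+\Theta\}$. By Duhamel's formula, their propagators satisfy
$$\mathbf 1(x_1\le\alpha)\,(U(t)-U'(t))\ \text{ is negligible}. \tag{4.2}$$

To obtain Hilbert–Schmidt operators we insert $\chi=\chi_0(\lambda^{100}X)\chi_0(\lambda^{100}P)$. Here $\chi_0\in C_c^\infty$ has values in $[0,1]$ and equals $1$ on the unit ball.

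**Proposition 8 (force estimate).** *Let $U(t)=e^{-itH_e}$ and fix $\beta\ne0$. W.o.p., for all $\Theta<r\le2L$ and $0\le t\le1/\eta_*$,*
$$\Big\|\int_0^tU(s)^*\,\lambda\partial^\beta V_r\,U(s)\,ds\ \chi\Big\|\lesssim\Theta^{5/2}\lambda\,t^{1/2}r^{-\gamma}. \tag{4.3}$$

*Proof.* Put
$$F=\lambda\partial^\beta V_r,\qquad\mu=\Theta\lambda r^{-1/2-\gamma},\qquad\rho=\Theta r,\qquad t_r=5\rho/c_0.$$
By (3.1), $\|\nabla^nF\|_\infty\lesssim\mu r^{-n}$. For $t\le t_r$, the trivial bound $\mu t\le\mu(t_rt)^{1/2}$ suffices. So assume $t>t_r$, which forces $r\le L$.

Write $Z(s)=U(s)^*ZU(s)$ for an operator $Z$, and let $U^0(s)=e^{-is\omega_e(P)}$. Define the finite random number
$$Q=\max_j\ \sup_{0<s\le1/\eta_*}\frac{\|(P_j(s)-P_j)\chi\|}{\lambda s^{1/2}}.$$

*Step 1: looking ahead.* We claim that
$$\big\|\big(F(t_r)-U^0(t_r)^*FU^0(t_r)\big)\chi\big\|\lesssim\Theta\mu\,Q\lambda t_r^{1/2}+\lambda^{50}. \tag{4.4}$$
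Velocities and forces are bounded. Hence $\chi$ commutes with $X$, $P$, $F$, $\nabla\omega_e(P)$, $U(s)$ and $U^0(s)$ up to $O(\lambda^{90})$, for $s\le1/\eta_*$. We move $\chi$ freely and absorb these errors in $\lambda^{50}$.

Lemma 5, applied in the variable $P$ to $U(s)\chi$, gives
$$\|(\partial_j\omega_e(P(s))-\partial_j\omega_e(P))\chi\|\lesssim Q\lambda s^{1/2}.$$
Integrating in $s$,
$$\|(X_j(t_r)-X_j-t_r\partial_j\omega_e(P))\chi\|\lesssim Q\lambda t_r^{3/2}.$$
For $Z=U(t_r)U^0(t_r)^*$, this says that $\|[X_j,Z\chi]\|\lesssim Q\lambda t_r^{3/2}$. The difference in (4.4) is $U(t_r)^*[F,Z]U^0(t_r)$. A second application of Lemma 5 proves (4.4), since $t_r/r\lesssim\Theta$.

Put $\Gamma(s)=U^0(t_r)U(s)$ and $t'=t-t_r$. Since $F(s+t_r)=U(s)^*F(t_r)U(s)$, we obtain
$$\int_0^tF(s)\,ds\,\chi=\int_0^{t'}\Gamma(s)^*F\Gamma(s)\,ds\,\chi+O\big(\mu t_r+t\,\Theta\mu Q\lambda t_r^{1/2}\big). \tag{4.5}$$

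*Step 2: a martingale in space.* Write $F=\sum_nF_n$, where $F_n$ is generated by $\Xi_r$ restricted to $n\rho\le x_1<(n+1)\rho$. There are polynomially many nonzero terms. Each $F_n$ is supported in $I_n=\{(n-1)\rho\le x_1\le(n+2)\rho\}$, and w.o.p. $\|F_n\|_\infty\lesssim\mu$.

Let $U_n$ be the propagator obtained by deleting $\Xi_r$ on $\{x_1\ge n\rho\}$, with all other scales unchanged. Its potential agrees with that of $U$ on $\{x_1\le(n-1)\rho\}$.

By Lemma 7 and the choice of $t_r$, the operator $F_nU^0(t_r)\mathbf 1(x_1\ge(n-2)\rho)$ is negligible. By (4.2), $F_nU^0(t_r)(U(s)-U_n(s))$ is therefore negligible. Hence
$$d_n:=\int_0^{t'}U_n(s)^*U^0(t_r)^*F_nU^0(t_r)U_n(s)\,ds=\int_0^{t'}\Gamma^*F_n\Gamma\,ds+\text{negligible}.$$

Let $\mathcal F_n$ be generated by all the other scales and by $\Xi_r$ on $\{x_1<(n+1)\rho\}$. Then $U_n$ is $\mathcal F_{n-1}$-measurable. The function $F_n$ is $\mathcal F_n$-measurable, centered and independent of $\mathcal F_{n-1}$. So the $d_n$ are exact self-adjoint martingale differences.

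By Lemma 7, up to a negligible error $\mathbf 1_{I_n}U^0(t_r)$ depends only on data in a slab of width $O(\rho)$. Thus (4.1) holds for $\Gamma$ and $I_n$. Duality and Cauchy–Schwarz give, up to negligible errors,
$$\sum_n\|d_n\phi\|^2\lesssim\rho\mu^2\sum_n\int_0^{t'}\|\mathbf 1_{I_n}\Gamma(s)\phi\|^2ds\lesssim\rho\mu^2t\,\|\phi\|^2 .$$
Lemma 6, applied to $d_n\chi$, bounds the main term of (4.5) by $\Theta\mu(\rho t)^{1/2}$ w.o.p. A union bound over $r$ and integer $t$ makes this simultaneous in $r$ and $t$, because a unit time interval contributes only $O(\mu)$.

*Step 3: closing the estimate.* We have shown that the left side of (4.3) is
$$\lesssim\Theta^{5/2}\lambda t^{1/2}r^{-\gamma}\,(1+Q\lambda t^{1/2}).$$
Now $P_j(t)-P_j=-\int_0^tU^*\lambda\partial_jV_{>\Theta}U\,ds$, and $\lambda t^{1/2}\le\Theta^{-6}$. Summing over $r$ for $|\beta|=1$ gives $Q\lesssim\Theta^{5/2}(1+\Theta^{-6}Q)$. Hence $Q\lesssim\Theta^{5/2}$, and (4.3) follows. ∎

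Put $D_e=|H_e-E-i\eta|^{1/2}$. W.o.p., for all $E\in\mathbb R$, $\eta\ge\eta_*$, $r>\Theta$ and all balls $B$ of radius $R\ge1$,
$$\|\mathbf 1_BD_e^{-1}\|^2\lesssim\Theta^2R,\qquad\|D_e^{-1}\,\lambda\partial^\beta V_r\,\chi\,D_e^{-1}\|\lesssim\Theta^{-3}r^{-\gamma}\quad(\beta\neq0). \tag{4.6}$$

To see this, take $\eta=\eta_*$, which suffices by monotonicity. Let $\Pi$ be the spectral window of half-width $\eta'\in[\eta_*,1]$ around $E$. By (3.7), (4.1) and (4.3),
$$\|\mathbf 1_B\Pi\|^2\lesssim\Theta R\eta',\qquad\|\Pi\,\lambda\partial^\beta V_r\chi\,\Pi\|\lesssim\Theta^{5/2}\lambda\eta'^{1/2}r^{-\gamma}.$$
Now sum over the $O(|\log\lambda|)$ dyadic spectral shells on each side, using the trivial operator bounds where $|H_e-E|\gtrsim1$. Since $\lambda\eta_*^{-1/2}=\Theta^{-6}$, this gives (4.6).

## 5. Estimates for the true Hamiltonian

For $z=E+i\eta$ put $G=(H-z)^{-1}$ and $D=|H-z|^{1/2}$. Note that $DGD$ is unitary.

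**Proposition 9.** *There is $N$ such that, for any given $a$ supported in $\mathbb R^d\times K$, the following hold w.o.p. For all $E\in J$, $\eta_1\le\eta\le1$, $\Theta\le r\le L$ and all balls $B$ of radius $R\ge1$,*
$$\|\mathbf 1_BD^{-1}\|^2\le\Theta^CR, \tag{5.1}$$
$$\|D^{-1}\lambda\partial_jV_{>r}D^{-1}\|\le\Theta^Cr^{-\gamma}, \tag{5.2}$$
$$\|D^{-1}\lambda[V_{>r},\operatorname{Op}(a)]D^{-1}\|\le\Theta^Cr^{-\gamma}|a|_N. \tag{5.3}$$

*Proof.* Since $|H-E-i\eta_*|\le\Theta^{13}|H-z|$, it suffices to prove the three estimates at $\eta_*$.

*Step 1: the smallest scales.* For a given symbol $a$, we claim that w.o.p., for all $E\in J$, $\eta\ge\eta_*$ and $e,e'$,
$$\|D_e^{-1}\operatorname{Op}(a)\,\lambda V_{\le\Theta}\,\chi D_{e'}^{-1}\|\le\Theta^{-1}|a|_0. \tag{5.4}$$
Condition on $V_{>\Theta}$. Splitting the remaining noise into cubes of side $\Theta^2$ gives $V_{\le\Theta}=\sum F_n$. The $F_n$ are independent and centered. They are supported in boundedly overlapping cubes $Q_n$ of side $3\Theta^2$, and w.o.p. $\|F_n\|_\infty\lesssim\Theta^{3/2}$.

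Both $\chi$ and $\operatorname{Op}(a)^*$ are integrals of translations times bounded functions of $X$. So (4.6) gives
$$\|\mathbf 1_{Q_n}\chi D_{e'}^{-1}\|^2\lesssim\Theta^4,\qquad\|\mathbf 1_{Q_n}\operatorname{Op}(a)^*D_e^{-1}\|^2\lesssim\Theta^4|a|_0^2.$$
Both square functions in Lemma 6 are therefore $O(\lambda^2\Theta^7\eta_*^{-1}|a|_0^2)=O(\Theta^{-5}|a|_0^2)$. This proves (5.4) for one $E$, with room to spare. A grid of energies of mesh $\eta_*$ gives it for all $E\in J$.

*Step 2: comparison of $H$ with $H_e$.* Let $\eta_*\le\eta\le1$ and $\Pi=\mathbf 1(|H-E|\le\eta)$. On the support of $b_0$ we have $|\omega-E|\gtrsim1$. Since $\lambda\|V\|_\infty\le\lambda^\gamma$ and $\|[V,b_0(P)]\|\lesssim\Theta$,
$$\|b_0(P)\Pi\|\lesssim\|(H-E)b_0(P)\Pi\|\lesssim\eta+\lambda\Theta\lesssim\eta^{1/2}. \tag{5.5}$$

Let $a$ have $k$-support in $\operatorname{supp}b_e'$. Put $A=\operatorname{Op}(a)$ and $\mathcal X_e(a)=\|D_eA\Pi\|$. We use the identity
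$$(H_e-z)A=A(H-z)+(\omega_e(P)A-AH_0)+\lambda[V_{>\Theta},A]-\lambda AV_{\le\Theta}.$$
Multiply by $D_e^{-1}$ on the left and by $\Pi$ on the right. The left side then has norm $\mathcal X_e(a)$. Fix $n$ with $\Theta^{-n}\le\lambda^{20}$.

- The first two terms contribute $O(\eta^{1/2}|a|_2)$. Indeed, $\|\omega_e(P)A-AH_0\|\lesssim\lambda^2|a|_2$ by (3.5).
- In the third term, expand by (3.4), insert $\chi$ using (3.6), and apply (4.6).
- In the last term, write $V_{\le\Theta}=V_{\le\Theta}b_0(P)+\sum_{e'}V_{\le\Theta}\chi b_{e'}(P)$, and apply (5.5) and (5.4).

With $Y=\eta^{1/2}+\Theta^{-1}\sum_{e'}\mathcal X_{e'}(b_{e'})$, the result is
$$\mathcal X_e(a)\lesssim Y|a|_n+\Theta^{-3}\sum_{1\le|\beta|<n}\mathcal X_e(\partial_k^\beta a).$$
Iterate $n$ times and finish with the trivial bound $\mathcal X_e(a)\lesssim|a|_1$. This involves only finitely many symbols, and gives $\mathcal X_e(a)\lesssim Y|a|_N$ for some $N$. Taking $a=b_e$ and summing over $e$ shows that $Y\lesssim\eta^{1/2}$.

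Now sum over dyadic spectral shells of $H$. For $|H-E|\gtrsim1$ we use that $D_eA$ is bounded. At $\eta=\eta_*$ we obtain
$$\|D_e\operatorname{Op}(a)D^{-1}\|\le\Theta|a|_N,\qquad\|b_0(P)D^{-1}\|\le\Theta. \tag{5.6}$$

*Step 3: conclusion.* Inserting $1=b_0(P)+\sum b_e(P)$, we get (5.1) from (4.6) and (5.6).

Let $F=\lambda\partial^\beta V_{>r}$ with $\beta\ne0$, and let $a'$ have $k$-support in $\operatorname{supp}b_e$. By (3.4) and (3.6),
$$F\operatorname{Op}(a')=b_e'(P)\,F\chi\operatorname{Op}(a')+O(\lambda^{10}|a'|_N).$$
Apply (5.6) on both sides and (4.6) in the middle. This gives
$$\|D^{-1}F\operatorname{Op}(a')D^{-1}\|\le\Theta^Cr^{-\gamma}|a'|_N.$$
Also $\|D^{-1}Fb_0(P)D^{-1}\|\le\eta_*^{-1/2}\|F\|_\infty\Theta\le r^{-\gamma}$. Taking $a'=b_e$ proves (5.2). For (5.3), write $a=\sum_eab_e$ and expand the commutator by (3.4), increasing $N$. ∎

Let $\|u\|_{(p)}$ be the $\ell^p$ norm, over unit lattice cubes, of the local $L^2$ norms of $u$.

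**Proposition 10.** *W.o.p., for $E\in J$ and $\eta=\eta_1$,*
$$\|D^{-1}\phi\|_{(4)}\le\Theta^C\lambda^{-1/2+\gamma/8}\|\phi\|\quad\text{for all }\phi.$$
*Consequently, for all $\phi,\phi'$ and $r\le L$,*
$$\Big(\int_{\le r}|\langle\phi',(\partial_wG)\phi\rangle|^2dw\Big)^{1/2}\le(\Theta r)^C\lambda^{\gamma/4}\|D^{-1}\phi'\|\,\|D^{-1}\phi\|. \tag{5.7}$$

*Proof.* Let $R=\lambda^{-\gamma}$. The Stein–Tomas theorem [19] says that Fourier extension maps $L^2$ of a sphere boundedly into $L^p(\mathbb R^d)$ for $p=2(d+1)/(d-1)$. Since $2\le p\le6$, we have $\|\cdot\|_{(6)}\le\|\cdot\|_{L^p}$.

Apply this on the spheres near $\omega=E$, and use Cauchy–Schwarz in the radial variable. For the other frequencies use $\|\cdot\|_{(6)}\le\|\cdot\|$. We get
$$\|u\|_{(6)}\lesssim R^{-1/2}\|u\|+R^{1/2}\|(H_0-E)u\|. \tag{5.8}$$

Let $u$ be a unit vector with spectral support in $|H-E|\le\eta'$, where $\eta_1\le\eta'\le1/R$. Take a smooth partition of unity $\vartheta_j$ subordinate to boundedly overlapping balls $B_j$ of radius $R$, and put
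$$\alpha_j=\|u\|_{L^2(2B_j)}+R\|(H-E)u\|_{L^2(2B_j)}.$$
Then $\sum\alpha_j^2\lesssim1$. By (5.1), applied to $u$ and to $R(H-E)u$, we have $\alpha_j^2\le\Theta^CR\eta'$.

Since $\lambda\|V\|_\infty\le1/R$, Caccioppoli's inequality gives $\|(H_0-E)\vartheta_ju\|\lesssim\alpha_j/R$. Hence (5.8) implies
$$\|u\|_{(6)}^6\lesssim R^{-3}\sum\alpha_j^6\le\Theta^C\eta'^2/R,\qquad\|u\|_{(4)}^4\le\|u\|\,\|u\|_{(6)}^3\le\Theta^C\eta'R^{-1/2}.$$
Summing over dyadic shells bounds the norm of $D^{-1}$ by $\Theta^C\eta_1^{-1/4}R^{-1/8}+O(R^{1/2})$. This proves the first claim.

For (5.7), use $\partial_wG=-\lambda Gv_wG$, the unitarity of $DGD$, and
$$\int_{\le r}|\langle u',v_wu\rangle|^2dw\le(\Theta r)^C\|u'\|_{(4)}^2\|u\|_{(4)}^2 .$$
The last bound holds because $v_w$ is bounded and supported in a ball of radius $\Theta r$. ∎

## 6. The local law

Put $G_0=(H_0-E-i\eta_0)^{-1}$.

**Proposition 11.** *There is $c_1>0$, independent of small $\kappa$, such that the following holds w.o.p. For all $E\in J$ and all balls $B$ of radius $\rho\ge1$ with center $|x_0|\le3L$,*
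$$\|\mathbf 1_B\,(G(E+i\eta_1)-G_0)\,\mathbf 1_B\|\le(\Theta\rho)^C\lambda^{c_1}.$$

*Proof.* The claim is trivial for $\rho\ge\lambda^{-1}$. By a union bound over polynomial grids, we may fix $E$ and $B$. Let $\phi,\phi'$ be deterministic, supported in a fixed multiple of $B$, and of $H^1$ norm at most $1$. In this proof $\preceq$ means $\le$ up to a factor $(\Theta\rho)^C$. Let $r_1\in[\Theta,L]$ be dyadic.

*Step 1: dilation.* Let $\mathcal D=(x-x_0)\cdot\nabla$, as in Mourre theory. From $[\mathcal D,H]=-2H+\lambda(2V+\mathcal DV)$ we get
$$2zG^2=[\mathcal D,G]-2G+\lambda G\,(2V+\mathcal DV)\,G. \tag{6.1}$$
We estimate matrix elements between $\phi'$ and $\phi$, for $\eta_1\le\eta\le\eta_0$.

By (5.1), the first two terms are $\preceq1$. Also $\|G\phi\|,\|G^*\phi'\|\preceq\eta^{-1/2}$, so the term with $2V$ is $\preceq\lambda^\gamma/\eta$.

For the large scales, note that
$$(H-z)(x-x_0)_jG\phi=(x-x_0)_j\phi-\partial_jG\phi,\qquad\|\nabla G\phi\|\lesssim\|G\phi\|+\|\phi\|.$$
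Hence $\|D(x-x_0)_jG\phi\|\preceq1/\eta$. Since $\|DG^*\phi'\|\preceq1$, estimate (5.2) shows that the term with $\mathcal DV_{>r_1}$ is $\preceq r_1^{-\gamma}/\eta$.

For the small scales, Gaussian integration by parts gives
$$\mathbb E_{\le r_1}\lambda G(\mathcal DV_{\le r_1})G=-\lambda^2\,\mathbb E_{\le r_1}G\Sigma G,\qquad\Sigma=\int_{\le r_1}\big(v_wG(\mathcal Dv_w)+(\mathcal Dv_w)Gv_w\big)dw.$$
For $w=(r,x')$ we have $\mathcal Dv_w=\tilde v_w-(x'-x_0)\cdot\nabla_{x'}v_w$, where
$$\tilde v_w=(\mathcal D\zeta)\,v_r(x-x')+\zeta(x)\,(x-x')\cdot\nabla v_r(x-x').$$
Integration by parts in $x'$ removes the large factor $x'-x_0$:
$$\Sigma=\int_{\le r_1}\big(v_wG\tilde v_w+\tilde v_wGv_w+d\,v_wGv_w\big)dw.$$
The functions $v_w$ and $\tilde v_w$ are $O(1)$ and supported in $|x-x'|\le\Theta r_1$. So $\|\Sigma\|\le(\Theta r_1)^C$ by (5.1).

Since $\partial_\eta G=iG^2$ and $|z|\gtrsim1$, we conclude that
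$$|\partial_\eta\mathbb E_{\le r_1}\langle\phi',G\phi\rangle|\preceq1+\eta^{-1}\big(\lambda^\gamma+r_1^{-\gamma}+\lambda^2r_1^C\big).$$

*Step 2: matrix elements.* Integrate from $\eta_1$ to $\eta_0$. At $\eta_0$, the resolvent identity gives $\|G-G_0\|\le\lambda^\gamma\eta_0^{-2}=\lambda^{\gamma/2}$. At $\eta_1$, remove the conditional expectation using (3.3) and (5.7). W.o.p.,
$$|\langle\phi',(G(E+i\eta_1)-G_0)\phi\rangle|\preceq r_1^{-\gamma}+r_1^C\lambda^{\gamma/4}.$$
Choose $r_1$ to be a small fixed power of $\lambda^{-1}$. The right side is then $\preceq\lambda^{\epsilon}$ for some $\epsilon=\epsilon(d,\theta)>0$.

*Step 3: operator norm.* Let $\vartheta$ be a smooth cutoff equal to $1$ on $B$ and supported in $2B$. Put $Z=\vartheta(G-G_0)\vartheta$. By (5.1) at $\eta_1$ and $\eta_0$, and Caccioppoli's inequality, $Z$ and $Z^*$ map $L^2$ to $H^1$ with norm $\preceq1$.

Expand in the Fourier basis of a cube of side $O(\rho)$ containing $2B$. Frequencies above $\Lambda$ contribute $\preceq\Lambda^{-1}$. There are $O((\rho\Lambda)^{2d})$ remaining entries, each $\preceq\Lambda^2\lambda^\epsilon$. Take $\Lambda=\lambda^{-\epsilon/(2d+3)}$. ∎

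## 7. Proof of Theorem 1

We may assume that $a$ is real and $c_1\le\gamma/8$. Write $A=\operatorname{Op}(a)$. Choose a smooth $f$ with values in $[0,1]$, supported in the interior of $J$ and equal to $1$ near $\omega(K)$. By (3.6) and $\|f(H)-f(H_0)\|\lesssim\lambda^\gamma$,
$$\|(1-f(H))A\|\lesssim\lambda^\gamma|a|_1.$$
It therefore suffices to study
$$\psi(t):=e^{-itH}f(H)\psi_0,\qquad\mathcal W_\tau(a)=\langle\psi(t),A\psi(t)\rangle,\qquad t=\tau/\lambda^2\le T.$$
Let $r_0\in[\Theta,L]$ be dyadic. The subscripts $\le$ and $>$ now refer to $r_0$, and $G=G(E+i\eta_1)$.

To keep all energies in $J$, define
$$u(E)=f(E)G\psi_0,\qquad\Psi(t)=\frac1{2\pi i}\int e^{-iEt}u(E)\,dE.$$
With $\check f(s)=\frac1{2\pi}\int e^{-iEs}f(E)\,dE$, we have
$$e^{\eta_1t}\Psi(t)=e^{-itH}\int_{-\infty}^t\check f(s)e^{\eta_1s}e^{isH}\psi_0\,ds.$$
Hence, deterministically,
$$\|e^{\eta_1t}\Psi(t)-\psi(t)\|\lesssim\eta_1+\langle t\rangle^{-2}\quad(0\le t\le T),\qquad\int_{\mathbb R}\|\Psi\|^2dt\lesssim T. \tag{7.1}$$

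### 7.1 Concentration

We claim that w.o.p.
$$|\mathcal W_\tau(a)-\mathbb E_\le\mathcal W_\tau(a)|\le(\Theta r_0)^C\lambda^{\gamma/4}|a|_1. \tag{7.2}$$
For $t\le\lambda^{-1/2}$, the bound $\|[H,A]\|\lesssim\lambda\Theta|a|_1$ shows that $\mathcal W_\tau(a)$ is this close to the deterministic number $\langle\psi_0,A\psi_0\rangle$.

For larger $t$, replace $\psi(t)$ by $e^{\eta_1t}\Psi(t)$ using (7.1). By (5.7), the noise gradient of $\langle\Psi(t),A\Psi(t)\rangle$ has norm at most
$$(\Theta r_0)^C\lambda^{\gamma/4}\int_J\|D^{-1}A\Psi(t)\|\,\|D^{-1}\psi_0\|\,dE.$$
The spectral theorem gives $\int_J\|D^{-1}\phi\|^2dE\lesssim|\log\lambda|\,\|\phi\|^2$. Now (3.3) proves (7.2).

### 7.2 The weak equation

Define the residual
$$\mathcal R_\tau(a)=\mathcal W_\tau(a)-\mathcal W_0(a)-\int_0^\tau\mathcal W_\sigma(\mathcal Ga)\,d\sigma.$$
We claim that, for each $\tau\le\Theta$, w.o.p.
$$|\mathbb E_\le\mathcal R_\tau(a)|\le\big(\Theta^Cr_0^{-\gamma}+(\Theta r_0)^C\lambda^{c_1}\big)|a|_N. \tag{7.3}$$
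Since $i[H_0,A]=\lambda^2\operatorname{Op}(k\cdot\nabla_xa)$, we only have to evaluate $\lambda\int_0^t\langle\psi,i[V,A]\psi\rangle\,ds$.

**Large scales.** Let $F=i\lambda[V_>,A]$ and $\phi(E)=\int_0^te^{iEs}\psi(s)\,ds$. By Plancherel, their contribution is $\frac1{2\pi}\int\langle\phi(E),F\phi(E)\rangle\,dE$. For real $x$ we have $|\int_0^te^{-isx}ds|\lesssim|x-i\eta_1|^{-1}$. The spectral theorem therefore gives
$$\int_J\|D\phi(E)\|^2dE\lesssim|\log\lambda|,\qquad\int_{\mathbb R\setminus J}\|\phi(E)\|^2dE\lesssim1.$$
By (5.3) and $\|F\|\lesssim\lambda\Theta|a|_1$, the contribution is at most $\Theta^C(r_0^{-\gamma}+\lambda)|a|_N$.

**Small scales.** We repeatedly use
$$\int_\le\|v_w\phi\|^2dw\lesssim r_0\|\phi\|^2. \tag{7.4}$$

*(i) Integration by parts.* Replacing $\psi$ by $e^{\eta_1s}\Psi$ costs $O(\lambda\Theta|a|_1)$, by (7.1). Let $\mathbf G$ act on functions of time by multiplying their Fourier transform by $G(E+i\eta_1)$. Then $\partial_w\Psi=-\lambda\mathbf Gv_w\Psi$. The conditional expectation of the small-scale term becomes
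$$-2\lambda^2\operatorname{Re}\mathbb E_\le\int_0^te^{2\eta_1s}\int_\le\big\langle i[v_w,A]\Psi(s),(\mathbf Gv_w\Psi)(s)\big\rangle\,dw\,ds. \tag{7.5}$$

*(ii) Removing recollisions.* Expand $A=\int W_{\xi,y}\,d\hat a$. Both $v_w\Psi$ and $[v_w,W_{\xi,y}]\Psi$ are supported in the ball of radius $\Theta r_0+|y|$ about $x'$. They vanish unless $|x'|\le3L$. Only energies in $J$ occur in $v_w\Psi$.

By Cauchy–Schwarz, Plancherel, (7.1), (7.4) and Proposition 11, replacing $G$ by $G_0$ in $\mathbf G$ costs
$$\lesssim\lambda^2T\,r_0\,\lambda^{c_1}\int\big(\Theta(\Theta r_0+|y|)\big)^Cd|\hat a|.$$
This is allowed in (7.3).

*(iii) Removing the memory.* Let $U_0(\sigma)=e^{-i\sigma H_0}$. Then
$$G_0v_wu(E)=i\int_0^\infty e^{-\eta_0\sigma}U_0(\sigma)\,v_w\,e^{iE\sigma}u(E)\,d\sigma.$$
We have $\|(e^{iE\sigma}-U_0(-\sigma))u(E)\|\le\sigma\|(H_0-E)u(E)\|$. Moreover $\|(H_0-E)u(E)\|\le f(E)+2\lambda^\gamma\|u(E)\|$, which is $O(\lambda^\gamma T^{1/2})$ in $L^2(dE)$. Replacing $e^{iE\sigma}$ by $U_0(-\sigma)$ thus costs
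$$O(\Theta r_0\eta_0^{-2}\lambda^\gamma|a|_0)=O(\Theta r_0\lambda^{\gamma/2}|a|_0).$$
Using (7.1) once more, (7.5) becomes, up to allowed errors,
$$2\lambda^2\operatorname{Re}\mathbb E_\le\int_0^t\!\int_0^\infty e^{-\eta_0\sigma}\int_\le\big\langle\psi(s),[v_w,A]U_0(\sigma)v_wU_0(-\sigma)\psi(s)\big\rangle\,dw\,d\sigma\,ds. \tag{7.6}$$

*(iv) Removing the cutoffs.* By (3.2) and $f(H)=\int\check f(s)e^{isH}ds$, the vectors $\phi=\psi(s)$, $U_0(-\sigma)\psi(s)$ and $A\psi(s)/|a|_1$ satisfy $\||x|\phi\|\lesssim T+\sigma$. Hence $\|(1-\zeta)\phi\|\lesssim(T+\sigma)/L$.

The bound (7.4) also holds without $\zeta$. So replacing $\zeta$ by $1$ in the two explicit factors $v_w$ of (7.6) costs $O(\Theta^2r_0\lambda^{3\gamma/4}|a|_1)$. Restoring the tails of $v_r$ in these factors is negligible. We may thus compute with
$$\int_\le v_w(x)v_w(\tilde x)\,dw=\int S_\le(p)e^{-ip\cdot(x-\tilde x)}dp,\qquad S_\le=S\,\Phi(r_0\,\cdot)^2.$$

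*(v) The collision operator.* Put $a^p(x,k)=a(x,k+p)-a(x,k)$ and $\Omega_p(k)=\omega(k+p)-\omega(k)$. We have the exact identities
$$U_0(\sigma)e^{ip\cdot X}U_0(-\sigma)=e^{ip\cdot X}e^{-i\sigma\Omega_p(P)},\qquad[e^{-ip\cdot X},A]e^{ip\cdot X}=\operatorname{Op}(a^p).$$
So the operator tested against $\psi(s)$ in (7.6) is
$$2\operatorname{Re}\int S_\le(p)\operatorname{Op}(a^p)\,(\eta_0+i\Omega_p(P))^{-1}dp.$$
By (3.5), up to $O(r_0^C\lambda^2\eta_0^{-2}|a|_1)$ this is the quantization of
$$\int S_\le(p)\,a^p(x,k)\,\frac{2\eta_0}{\eta_0^2+\Omega_p(k)^2}\,dp. \tag{7.7}$$

For each Fourier component $a_\xi$, the expression (7.7) differs from $\mathcal L[S_\le]a_\xi$ by $O(r_0^C\eta_0^{1/2}\|a_\xi\|_{C^1})$, uniformly in $k$. There are two cases.

- If $\omega(k)\notin J$, then $a_\xi(k)=0$, and $|\Omega_p(k)|\gtrsim1$ on the support of the integrand.
- If $\omega(k)\in J$, then (7.7) is a Poisson integral in the variable $\omega(k+p)$. Its density is integrable and is Lipschitz near $J$, with bounds $O(r_0^C\|a_\xi\|_{C^1})$.

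Finally, Lemma 4(a) gives $\|(\mathcal L-\mathcal L[S_\le])a_\xi\|_\infty\lesssim r_0^{-2\gamma}\|a_\xi\|_{C^2}$. Formula (3.5) turns these uniform bounds into operator bounds. Thus (7.6) equals $\mathbb E_\le\int_0^\tau\mathcal W_\sigma(\mathcal La)\,d\sigma$ up to allowed errors. This proves (7.3).

### 7.3 Conclusion

Choose $r_0$ to be a small fixed power of $\lambda^{-1}$, so that $r_0^C\lambda^{c_1}\le\lambda^{c_1/2}$. Then choose $\kappa$ small. Since the exponents $C$ do not depend on $\kappa$, we can arrange that $\Theta\le\min(r_0,r_1)$ and that the right sides of (7.2) and (7.3) are at most $\lambda^{c_2}|a|_N$, for some $c_2>0$. This fixes $N$.

Let $a_\sigma=e^{\sigma\mathcal G}a$. Differentiating $\mathcal W_\sigma(a_{\tau-\sigma})$ in $\sigma$ and integrating by parts gives
$$\mathcal W_\tau(a)-\mathcal W_0(a_\tau)=\mathcal R_\tau(a)+\int_0^\tau\mathcal R_\sigma(\mathcal Ga_{\tau-\sigma})\,d\sigma.$$
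Apply $\mathbb E_\le$, and use (7.2), (7.3), Minkowski's inequality and Lemma 4(b). For every $q$ and $\tau\le\Theta$,
$$\big\|\mathcal W_\tau(a)-\langle\psi_0,\operatorname{Op}(a_\tau)\psi_0\rangle\big\|_{L^q(\mathbb P)}\lesssim_q\lambda^{c_2}(1+\tau)^{N'+1}|a|_{N'}.$$
For $c>0$ small and $\tau\le\lambda^{-c}$, the right side is $O(\lambda^{2c}|a|_{N'})$. Markov's inequality gives the assertion for each $\tau$, with $N'$ in place of $N$. W.o.p. both terms are Lipschitz in $\tau$ with a constant polynomial in $\lambda^{-1}$. A union bound over a grid gives the supremum. ∎

## 8. Proofs of the corollaries

In both proofs, $b$ is a smooth radial cutoff with values in $[0,1]$, supported in an annulus and equal to $1$ on $\operatorname{supp}\hat\psi_0$. We enlarge $K$ to contain its support. Since $\mathcal Gb=0$, Theorem 1 gives $\|(1-b(P))\psi(t)\|\to0$ in probability. So we may multiply observables by $b$.

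**Proof of Corollary 2.** By density and unitarity, we may assume $\hat\psi_0\in C_c^\infty(\mathbb R^d\setminus\{0\})$. Put $\epsilon=\tau^{-1/2}$ and apply Theorem 1 to $a=F(\epsilon x)b(k)$. By (3.5) and dominated convergence, it suffices to show, for fixed $\xi$ and uniformly on $K$, that
$$e^{\tau(\mathcal L+i\epsilon\xi\cdot k)}1\to e^{-\xi\cdot\mathsf D\xi}.$$

The jump kernel is symmetric and bounded below. By Doeblin's argument, $e^{s\mathcal L}$ converges exponentially to the spherical average in the supremum norm, uniformly over the spheres in $K$. So there are uniformly bounded correctors
$$h_1=(-\mathcal L)^{-1}(\xi\cdot k),\qquad h_2=(-\mathcal L)^{-1}\big((\xi\cdot k)h_1-\xi\cdot\mathsf D\xi\big).$$
The function $h=1+i\epsilon h_1-\epsilon^2h_2$ satisfies
$$(\mathcal L+i\epsilon\xi\cdot k)h=-\epsilon^2(\xi\cdot\mathsf D\xi)h+O(\epsilon^3).$$
The semigroup is a contraction, so Duhamel's formula gives the claim with error $O(\epsilon)$. ∎

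**Proof of Corollary 3.** Let $h_\ell(k)=e^{i\ell y\cdot k}$ and $\Gamma(k)=\sigma_\theta|y_k^\perp|^\theta/|k|$. Since $|bh_\ell|_N\lesssim\ell^N$, Theorem 1 applies to $bh_\ell$ with a vanishing error if $c'<c/N$.

In normal coordinates $v$ on the sphere, the odd part of the kernel contributes to $\mathcal Lh_\ell$ at most a constant times
$$\int_{|v|\lesssim1}\min(1,\ell|v|)\,|v|^{-(d-2+\theta)}dv=o(\ell^\theta).$$
In the even part, pair $v$ with $-v$ and substitute $v=q/\ell$. Dominated convergence gives
$$\mathcal Lh_\ell=-\ell^\theta(\Gamma+o(1))h_\ell\quad\text{uniformly on }K.$$

The Markov kernel of $e^{\tau\mathcal L}$ has mean square displacement $O(\tau)$, and $\Gamma$ is uniformly continuous on $K$. Hence $g_s=e^{s\ell^{-\theta}\mathcal L}h_\ell$ satisfies $\partial_sg_s=-\Gamma g_s+o(1)$, uniformly for bounded $s$. Therefore $g_s=e^{-s\Gamma}h_\ell+o(1)$, which is the claim. ∎
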